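\documentclass[aps,pre,onecolumn,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,urlcolor=blue,citecolor=blue]{hyperref}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\TT}{\mathrm{T}}

\begin{document}
\title{The complete set of rogue waves in coupled defocusing and focusing systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all rogue waves of the $N$-component nonlinear Schr\"{o}dinger equations with defocusing, focusing, or mixed nonlinearity, on plane waves with distinct frequencies. No form of the solution is assumed. We prove that a smooth solution with bounded derivatives, which approaches the background in every spatial-temporal direction and whose total intensity deviation decays with an exponent larger than $3/2$, is a rational modulation of the background. These solutions are in one-to-one correspondence with explicit data attached to the complex roots of the zero-frequency dispersion relation of modulation instability. Such a root is therefore necessary and sufficient for the existence of a rogue wave. As examples, we show that the Peregrine hierarchy exhausts the scalar case, list all rogue waves of the two-component defocusing system, and give the selection rule of fundamental patterns for every $N$.
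\end{abstract}

\maketitle

\section{Introduction}

Rogue waves (RWs) rise out of a uniform wave train and then return to it. Their standard model is the Peregrine solution of the focusing nonlinear Schr\"{o}dinger equation (NLSE) \cite{Peregrine}, the first member of a hierarchy of rational solutions \cite{AAS,OY,DM} whose structure is still being studied \cite{Gaillard,Conte}. Coupled NLSEs admit RWs even in the defocusing regime \cite{Baronio14}, where they have been observed in optical fibers \cite{Frisquet}. Baronio \textit{et al.} found that the known RW solutions exist in the same parameter region as baseband modulation instability (MI), and proposed this as a general criterion \cite{Baronio14,Baronio15}. The relation was later sharpened to an equation \cite{Ling17,Chen22}. In particular, Qin, Ling, and Zhao \cite{QLZ} showed that the parameter of the fundamental $N$-component RW solves the zero-frequency MI dispersion relation in both regimes. They also classified the eye-shaped (ES), four-petaled (FP), and anti-eye-shaped (AES) patterns for $N=2$. Many higher-order vector RWs and their patterns have been obtained from simple and multiple roots of the same equation \cite{ZLY,ZHFW,LinLing,Deng,CWWZ}.

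However, these works begin with a construction, usually a Darboux transformation or a bilinear ansatz, and find the backgrounds on which it succeeds. This leaves two questions. Can an RW of another form, rational or not, exist where the construction fails? Where it succeeds, does it give all RWs? The robust inverse scattering transform \cite{BM} accommodates the scalar rational RWs, and Liu, Wei, and Yang \cite{LWY} used that method to prove that lump-type solutions of a Boussinesq equation are rational. We know of no corresponding theorem for the NLSE, even for $N=1$.

In this work, we answer both questions for every $N$ and all signs of the nonlinearity. We define an RW by its localization alone, and prove that each one is given by a Gram formula built on the complex MI roots, with uniquely determined parameters. The correspondence of Ref.~\cite{QLZ} is the case of a quadratic denominator. The Gram formula itself is a binary Darboux transformation \cite{MS}, of the kind used in Refs.~\cite{OY,ZHFW} and for lumps of the Kadomtsev--Petviashvili (KP) equation \cite{CZ}. The new result is its completeness. We take from Dubrovin \textit{et al.} \cite{DMKM} the treatment of the NLSE as a linear Schr\"{o}dinger equation with a self-consistent potential, and the use of residues to verify self-consistency. The Green functions below come from the scattering theory of KP-I \cite{Manakov,FA,Zhou}, where meromorphic eigenfunctions are known to describe lumps \cite{AV}.

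In Sec.~\ref{sec2}, we state the classification theorem, verify the solutions, and list their families and fundamental patterns. In Sec.~\ref{sec3}, we prove that there are no other RWs. Section~\ref{sec4} gives the consequences for defocusing fibers, and Sec.~\ref{sec5} contains our conclusions.

\section{Rogue wave families in coupled nonlinear Schr\"{o}dinger systems}\label{sec2}

\subsection{The general vector rogue wave solutions}\label{sec2a}

We consider the dimensionless $N$-component NLSE
\begin{equation}\label{model}
\ii\phi_{j,\xi}+\frac12\phi_{j,\tau\tau}+\Big(\sum_{l=1}^N\sigma_l|\phi_l|^2\Big)\phi_j=0,\qquad j=1,\dots,N,
\end{equation}
where $\xi$ is the distance, $\tau$ is the retarded time, $N\geq1$, and $\sigma_l=\pm1$. The system is defocusing if all $\sigma_l=-1$ and focusing if all $\sigma_l=1$. The background is $a_j\mathrm{e}^{\ii\theta_j}$, with $\theta_j=b_j\tau+(\sum_l\sigma_la_l^2-b_j^2/2)\xi$. Throughout, $a_j>0$ and the real frequencies $b_j$ are distinct.

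Let $r=(1+\tau^2+\xi^2)^{1/2}$ and $v=\sum_l\sigma_l(|\phi_l|^2-a_l^2)$. We call a smooth solution on $\mathbb{R}^2$ \textit{localized} if it is bounded together with each of its derivatives and, as $r\to\infty$,
\begin{equation}\label{loc}
\phi_j-a_j\mathrm{e}^{\ii\theta_j}\to0,\qquad v=O(r^{-\alpha})\quad\text{for some }\alpha>3/2.
\end{equation}
An \textit{RW} is a localized solution other than the background. The rate in Eq.~\eqref{loc} is imposed to exclude ordinary dispersive radiation, which also fades away. The Peregrine solution has $\alpha=2$.

The background enters through the rational function
\begin{equation}\label{E}
E(k)=k-\sum_{j=1}^N\frac{\sigma_ja_j^2}{k-b_j},\qquad
E'(k)=1+\sum_{j=1}^N\frac{\sigma_ja_j^2}{(k-b_j)^2}.
\end{equation}
We call a zero $\kappa$ of $E'$ with $\Im\kappa>0$ an \textit{MI root}. The equation $E'(-\chi)=0$ is the determining equation of Ref.~\cite{QLZ}.

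Put $e_k=\exp[\ii(k\tau-k^2\xi/2)]$ and $D=-\ii\partial_\tau$. For $\Im\kappa>0$, let $V_\kappa$ be the span of the functions $\partial_k^de_k|_{k=\kappa}$, $d\geq0$. The \textit{degree} of an element of $V_\kappa$ is the largest $d$ occurring in it. The elements of $V=\bigoplus_\kappa V_\kappa$ solve the free Schr\"{o}dinger equation, decay as $\tau\to+\infty$, and are determined by their values at one $\xi$. The operator $E(D)$ acts on $V$ by $E(D)\partial_k^de_k=\partial_k^d[E(k)e_k]$. A finite-dimensional subspace $F\subset V$ is \textit{admissible} if
\begin{equation}\label{adm}
\text{(a) } F=\bigoplus_\kappa F_\kappa\text{ with }F_\kappa\subset V_\kappa;\qquad
\text{(b) } e_\kappa\notin F\text{ for all }\kappa;\qquad
\text{(c) } E(D)F\subset F.
\end{equation}
For a basis $f=(f_1,\dots,f_n)^\TT$ of $F$, define
\begin{equation}\label{T}
M=\int_\tau^\infty f^*f^\TT\dd\tau',\qquad u^\TT=-f^\TT M^{-1},\qquad Tg=g+u^\TT\int_\tau^\infty f^*g\,\dd\tau',
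\end{equation}
where the asterisk denotes complex conjugation. The Gram matrix $M$ is positive definite, and $T$ does not depend on the basis. With $n_\kappa=\dim F_\kappa$, we set
\begin{equation}\label{RW}
\phi_j=a_j\mathrm{e}^{\ii\theta_j}\,\frac{Te_{b_j}}{B(b_j)\,e_{b_j}},\qquad
B(k)=\prod_\kappa\Big(\frac{k-\kappa}{k-\kappa^*}\Big)^{n_\kappa}.
\end{equation}

\medskip
\noindent\textbf{Theorem.} \textit{Equation~\eqref{RW} is a bijection from the admissible spaces onto the localized solutions of Eq.~\eqref{model}, with $F=\{0\}$ giving the background. For every localized solution, each $\phi_j\mathrm{e}^{-\ii\theta_j}$ is a rational function of $(\tau,\xi)$. Only MI roots $\kappa$ can have $F_\kappa\neq\{0\}$, and RWs exist if and only if there is an MI root.}
\medskip

We first verify that Eq.~\eqref{RW} is a localized solution. Let $F$ be any finite-dimensional subspace of $V$. For $c=\int_\tau^\infty f^*g\,\dd\tau'$, we have $(M^{-1}c)_\tau=-M^{-1}f^*Tg$. Since also $Tf_a=0$, the kernel of $T$ on $V$ is exactly $F$. The function $\varrho(k)=Te_k/e_k$ is rational in $k$, with poles only in the lower half-plane. Integration by parts gives
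\begin{equation}\label{expand}
\varrho(k)=1+\frac{\ii A_0}{k}-\frac{A_1}{k^2}+O(k^{-3}),\qquad A_0=u^\TT f^*,\quad A_1=u^\TT f_\tau^*.
\end{equation}
From $M_\tau=-f^*f^\TT$ and $M_\xi=-\frac{\ii}{2}(f^*f_\tau^\TT-f_\tau^*f^\TT)$, we obtain
\begin{equation}\label{grad}
\partial_\tau\ln\det M=A_0,\qquad \partial_\xi\ln\det M=\Im A_1,\qquad
\tilde v:=\partial_\tau^2\ln\det M=2\Re A_1-A_0^2.
\end{equation}
Let $\tilde H=\ii\partial_\xi+\frac12\partial_\tau^2+\tilde v$. If $g\in V$, or $g=e_k$ with real $k$, then $\ii c_\xi+\frac12c_{\tau\tau}=-f_\tau^*g$, and hence $\tilde HTg=(\tilde Hu)^\TT c$. The choice $g=f_1,\dots,f_n$ gives $\tilde Hu=0$. Therefore $\tilde HTe_k=0$.

Next, assume (a). Choose a basis of each $F_\kappa$ with distinct degrees, let $\mathcal{D}_\kappa$ be the set of these degrees, and put
\begin{equation}\label{gamma}
\gamma_\kappa=\sum_{d\in\mathcal{D}_\kappa}d-\frac{n_\kappa(n_\kappa-1)}{2}.
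\end{equation}
Write $f_a=P_a(\partial_k)e_k|_{k=\kappa_a}$ with polynomials $P_a$. By multilinearity, $\det M$ is obtained by applying $\prod_aP_a(\partial_{k_a})P_a^*(\partial_{l_a})$, at $k_a=\kappa_a$ and $l_a=\kappa_a^*$, to the Cauchy determinant
\begin{equation}\label{cauchy}
\det\Big[\frac{\ii\,e_{k_b}}{e_{l_a}(k_b-l_a)}\Big]
=\ii^n\,\frac{\prod_{a<b}(k_b-k_a)(l_a-l_b)}{\prod_{a,b}(k_b-l_a)}\prod_a\frac{e_{k_a}}{e_{l_a}}.
\end{equation}
The bordered determinant $\varrho(k)\det M$ is obtained in the same way, with the extra factor $\prod_a(k-k_a)/(k-l_a)$.

In the variables $k_a$ belonging to one $\kappa$, the prefactor in Eq.~\eqref{cauchy} is a Vandermonde product of degree $n_\kappa(n_\kappa-1)/2$ times a nonvanishing function. At most $\gamma_\kappa$ of these derivatives can thus fall on the exponentials. The resulting term of degree $\gamma_\kappa$ is a nonzero constant times the Wronskian of the monomials $z^d$, $d\in\mathcal{D}_\kappa$, at $z=\ii(\tau-\kappa\xi)$. This is a nonzero multiple of $z^{\gamma_\kappa}$. The variables $l_a$ give the conjugate factor. Consequently,
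\begin{equation}\label{Delta}
\det M=\Delta\prod_\kappa|e_\kappa|^{2n_\kappa},\qquad
\Delta=C\prod_\kappa|\tau-\kappa\xi|^{2\gamma_\kappa}+\text{terms of lower degree},
\end{equation}
where $\Delta$ is a positive polynomial and $C>0$. Likewise, $\varrho(k)\Delta$ is a polynomial in $(\tau,\xi)$ that differs from $B(k)\Delta$ by terms of lower degree. The leading part of $\Delta$ vanishes nowhere outside the origin. Thus $\varrho(k)$ is rational in $(\tau,\xi)$ with bounded derivatives, and
\begin{equation}\label{far}
\varrho(k)=B(k)+O(r^{-1}),\qquad
\tilde v=-2\Re\sum_\kappa\frac{\gamma_\kappa}{(\tau-\kappa\xi)^2}+O(r^{-3}).
\end{equation}

Finally, assume (c) as well, and let $\Gamma(k)=\varrho(k)\varrho(k^*)^*$. Equations~\eqref{expand} and \eqref{grad} give $\Gamma=1-\tilde v/k^2+O(k^{-3})$, so the finite residues of $E(\Gamma-1)$ add up to $-\tilde v$. By analytic continuation from real $k$,
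\[
\Gamma(k)=(Te_k)\Big(e_k^{-1}+u^\dagger\int_\tau^\infty f\,e_k^{-1}\dd\tau'\Big).
\]
The integral $\int_\tau^\infty e_le_k^{-1}\dd\tau'$ equals $-\ii/(k-l)$ plus an entire function of $k$ and $l$. The residues in the upper half-plane therefore add up to $-\ii\sum_au_a^*\,TE(D)f_a$, which is zero by (c). Those in the lower half-plane are their conjugates. Only the poles $b_j$ remain, and since $|B(b_j)|=1$,
\[
\tilde v=\sum_j\sigma_ja_j^2[\Gamma(b_j)-1]=\sum_j\sigma_j(|\phi_j|^2-a_j^2)=v.
\]
Together with $\tilde HTe_{b_j}=0$ and Eq.~\eqref{far}, this shows that Eq.~\eqref{RW} is a localized solution with $\alpha=2$.

\subsection{The classification of rogue wave families}\label{sec2b}

The admissible spaces can be listed explicitly. Let $E(k)-E(\kappa)$ vanish to order $\nu$ at $\kappa$. The operator $E(D)-E(\kappa)$ annihilates the elements of $V_\kappa$ of degree less than $\nu$, and lowers every other degree by exactly $\nu$. By (b) and (c), $\mathcal{D}_\kappa$ omits $0$, and it contains $d-\nu$ whenever it contains $d\geq\nu$. Hence
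\begin{equation}\label{degrees}
\mathcal{D}_\kappa=\bigcup_{s=1}^{\nu-1}\{s+\nu p:\ 0\leq p<n_s\}
\end{equation}
for some integers $n_1,\dots,n_{\nu-1}\geq0$. If $\kappa$ is not an MI root, then $\nu=1$ and $F_\kappa=\{0\}$.

For each $s$ with $n_s>0$, put $d_s=s+\nu(n_s-1)$. Gaussian elimination shows that $F_\kappa$ has exactly one element of the form
\begin{equation}\label{gen}
\Big(\partial_k^{d_s}+\sum_{0\leq d<d_s,\ d\notin\mathcal{D}_\kappa}c_{s,d}\,\partial_k^d\Big)e_k\Big|_{k=\kappa}.
\end{equation}
These elements and their nonzero images under powers of $E(D)-E(\kappa)$ have each degree in $\mathcal{D}_\kappa$ once, so they form a basis. Conversely, any complex numbers $c_{s,d}$ generate an admissible space in this way. An RW is thus specified uniquely by the integers $n_s$ and the coefficients $c_{s,d}$, chosen independently at each MI root. Index sets of the type \eqref{degrees} appear in the determinant solutions of Ref.~\cite{ZHFW}.

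A simple root carries one integer $n$, with $\mathcal{D}_\kappa=\{1,3,\dots,2n-1\}$, $\gamma_\kappa=n(n+1)/2$, and $n$ complex coefficients. The scalar focusing NLSE has the single MI root $b_1+\ii a_1$. Its RWs are therefore exactly the Peregrine hierarchy, in the Gram form of Ref.~\cite{OY}, with $2n$ real parameters at order $n$ including translations. The scalar defocusing NLSE has no MI root and no RW.

\subsection{The pattern selection rule of fundamental vector rogue waves}

Since $\gamma_\kappa\geq n_\kappa$, the polynomial $\Delta$ is quadratic only when $F$ is spanned by one function $(\tau-\kappa\xi+c)e_\kappa$. The constant $c$ translates the solution. With $\chi=\chi_R+\ii\chi_I=-\kappa^*$ and $c=-1/(2\chi_I)$, Eq.~\eqref{RW} becomes the fundamental RW of Refs.~\cite{Ling17,QLZ},
\begin{equation}\label{fund}
\phi_j=a_j\mathrm{e}^{\ii\theta_j}\Big\{1+\frac{2\ii(\chi_R+b_j)(\tau+\chi_R\xi)-2\ii\chi_I^2\xi-1}{|\chi+b_j|^2\,[(\tau+\chi_R\xi)^2+\chi_I^2\xi^2+1/(4\chi_I^2)]}\Big\}.
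\end{equation}
Its $j$-th component is ES, FP, or AES when $(\chi_R+b_j)^2/\chi_I^2$ lies in $[0,\frac13]$, $(\frac13,3)$, or $[3,\infty)$, respectively \cite{QLZ}. The possible combinations obey the following rule.

\textit{For $N\geq2$, an assignment of patterns to the components occurs on some defocusing background if and only if it contains at least one AES or at least two FP. It occurs on some focusing background if and only if it contains at least one ES or at least two FP.}

To prove this, put $\omega_j=(\kappa^*-b_j)/(\kappa-b_j)$, which runs once over the unit circle without the point $1$ as $b_j$ varies. The three patterns correspond to $\Re\omega_j\leq-\frac12$, $|\Re\omega_j|<\frac12$, and $\Re\omega_j\geq\frac12$. In the defocusing case, $E'(\kappa)=0$ reads $\sum_jp_j\omega_j=1$, where the weights $p_j=a_j^2/|\kappa-b_j|^2$ are arbitrary positive numbers.

If there is no AES and at most one FP, then up to a common conjugation all $\omega_j$ lie in the half-plane $\pi/3\leq\arg\omega\leq4\pi/3$, which does not contain $1$. If there is an AES component, give it the argument $-\pi/6$, and give a second component the argument $\pi/6$, $\pi/2$, or $3\pi/4$ according to its pattern. If there are two FP components, give them the arguments $\pm5\pi/12$. In either case $1$ is interior to the cone of these two points. The other components can then be added at distinct points of the required arcs with small weights. The focusing rule follows on replacing $\omega_j$ by $-\omega_j$.

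For $N=2$, this recovers the lists of Ref.~\cite{QLZ}. For every $N\geq2$, exactly two unordered combinations are forbidden in each regime.

\section{The complete correspondence between modulation instability and rogue waves}\label{sec3}

Linearizing Eq.~\eqref{model} about the background, with perturbations proportional to $\exp[\ii\mu(\tau+\Omega\xi)]$, gives the usual dispersion relation
\begin{equation}\label{MI}
1+\sum_{j=1}^N\frac{\sigma_ja_j^2}{(\Omega+b_j)^2-\mu^2/4}=\frac{E(-\Omega+\mu/2)-E(-\Omega-\mu/2)}{\mu}=0.
\end{equation}
An MI root $\kappa$ thus describes a branch whose gain $|\mu\,\Im\Omega|$ behaves as $|\mu|\,\Im\kappa$ for $\mu\to0$. We now show that every localized solution is built on these roots, which completes the proof of the theorem.

Fix a localized solution, and put $q_j=\phi_j\exp(-\ii\xi\sum_l\sigma_la_l^2)$. Then
\[
Hq_j=0,\qquad H=\ii\partial_\xi+\tfrac12\partial_\tau^2+v,\qquad q_j-a_je_{b_j}\to0\quad(r\to\infty).
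\]
Since all derivatives of $v$ are bounded, interpolation on unit discs shows that they are all $O(r^{-\alpha})$, after a slight decrease of $\alpha>3/2$. Below, $L^2$ and the Sobolev spaces $\mathcal{H}^n$ refer to the variable $\tau$. The norms of $v$ and its derivatives in $L^2$ and $L^\infty$ are integrable in $\xi$.

\subsection{The transparency of a rogue wave}

Let $U(\xi,s)$ be the propagator of $H\zeta=0$, and let $U_0(\xi)=\exp(-\ii\xi D^2/2)$. The propagator is unitary on $L^2$ and, by Gronwall's inequality, uniformly bounded on each $\mathcal{H}^n$. The wave operators
\[
W_\pm(\xi)=\lim_{s\to\pm\infty}U(\xi,s)U_0(s-\xi)
\]
exist in operator norm and are unitary. For $g\in L^2$, let $\zeta(\xi)=U(\xi,0)W_-(0)g$. Then $U_0(-\xi)\zeta(\xi)$ tends to $g$ as $\xi\to-\infty$ and to $Sg$ as $\xi\to+\infty$, where $S=W_+(0)^\dagger W_-(0)$ and
\begin{equation}\label{S}
(S-1)g=\ii\int_{\mathbb{R}}U_0(-s)\,v(s)\zeta(s)\,\dd s.
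\end{equation}
We claim that $S=1$, so that an RW does not scatter a linear probe wave.

Consider the $\tau$ part of the Lax pair, as an operator from $(\mathcal{H}^1)^{N+1}$ to $(L^2)^{N+1}$:
\begin{equation}\label{Lax}
\mathcal{L}(\xi)(\psi,y_1,\dots,y_N)=\Big((D-\ii)\psi-\ii\sum_j\sigma_jq_jy_j,\ \ y_{1,\tau}-q_1^*\psi,\ \dots,\ y_{N,\tau}-q_N^*\psi\Big).
\end{equation}
On the background, the substitution $y_j=e_{b_j}^*z_j$ leads to constant coefficients. The determinant of the symbol is $\ii^N[E(k)-\ii]\prod_j(k-b_j)$, a polynomial without real zeros. The background operator therefore has an inverse bounded uniformly in $\xi$, whose upper left entry is $R_0=[E(D)-\ii]^{-1}$.

The operator $\mathcal{L}(\xi)$ differs from it by multiplication with functions vanishing as $|\tau|\to\infty$, so it is Fredholm of index zero. An element of its kernel satisfies $(|\psi|^2+\sum_j\sigma_j|y_j|^2)_\tau=-2|\psi|^2$. Integration gives $\psi=0$, and then $y_j=0$. Hence $\mathcal{L}(\xi)$ is invertible. Its inverse maps $\mathcal{H}^n$ to $\mathcal{H}^{n+1}$ and is smooth in $\xi$. Its upper left entry $R(\xi)$ tends to $R_0$ in norm as $|\xi|\to\infty$.

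Let $\zeta$ solve $H\zeta=0$ with values in every $\mathcal{H}^n$, and let $(\psi,y)=\mathcal{L}^{-1}(\zeta,0)$. Define
\[
\tilde\psi=H\psi,\qquad \tilde y_j=\ii y_{j,\xi}+\tfrac12(q_j^*\psi_\tau-q_{j,\tau}^*\psi).
\]
Using $Hq_j=0$ and $y_{j,\tau}=q_j^*\psi$, we find
\[
\tilde y_{j,\tau}=q_j^*\tilde\psi,\qquad H\psi_\tau=\tilde\psi_\tau-v_\tau\psi,\qquad H(q_jy_j)=q_j\tilde y_j+(|q_j|^2)_\tau\psi.
\]
Apply $H$ to $(D-\ii)\psi-\ii\sum_j\sigma_jq_jy_j=\zeta$. The terms containing $\psi$ cancel because $v_\tau=\sum_j\sigma_j(|q_j|^2)_\tau$. We get $\mathcal{L}(\tilde\psi,\tilde y)=0$, and so $H\psi=0$. By density, $R(\xi)U(\xi,s)=U(\xi,s)R(s)$ on $L^2$. The limits $s\to\pm\infty$ give
\begin{equation}\label{inter}
R(\xi)W_\pm(\xi)=W_\pm(\xi)R_0,\qquad SR_0=R_0S.
\end{equation}

Moreover, $S-1$ is compact. For a continuous cutoff $0\leq\rho\leq1$ of compact support in $\mathbb{R}^2$, consider the map $JY=\int U_0(-s)(\rho Y)(s)\,\dd s$ from $L^2(\mathbb{R}^2)$ to $L^2$. The kernel of $J^\dagger J$ has compact support and is bounded by $|\xi-\xi'|^{-1/2}$. Its part with $|\xi-\xi'|<\epsilon$ has norm $O(\epsilon^{1/2})$ by Schur's test, and the rest is Hilbert--Schmidt. Thus $J$ is compact. By Eq.~\eqref{S}, $S-1$ differs from the compact map $g\mapsto\ii J(v\zeta)$ by at most $\int\|(1-\rho)v\|_\infty\dd s$, which can be made arbitrarily small.

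If the compact normal operator $S-1$ were nonzero, it would have a nonzero finite-dimensional eigenspace. This space would be invariant under $R_0$ and would contain an eigenvector of $R_0$. But $R_0$ is a Fourier multiplier with a nonconstant rational symbol, and has no eigenvector. Therefore $S=1$.

Since $v\zeta\in L^1(\mathbb{R}^2)$, the Fourier transform of Eq.~\eqref{S} is continuous. It follows that
\begin{equation}\label{orth}
\iint e_k^*\,v\,\zeta\,\dd\tau\,\dd\xi=0
\end{equation}
for every real $k$ and every $L^2$ solution $\zeta$.

\subsection{The rationality of the eigenfunction}

We seek solutions $\psi_k=m(k)e_k$ of $H\psi_k=0$ from the integral equations
\begin{equation}\label{LS}
m=1+K_k^\pm m,\qquad K_k^\pm m=G_k^\pm\star(vm),\qquad \pm\Im k\geq0.
\end{equation}
Here $\star$ is convolution in $(\tau,\xi)$, and
\[
G_k^\pm(\tau,\xi)=\frac{\ii\,\mathrm{sgn}\,\xi}{2\pi}\int_{\pm p\xi<0}\mathrm{e}^{\ii p\tau-\ii(p^2/2+kp)\xi}\,\dd p.
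\]
Because $G_k^-(\tau,\xi)=G_{k^*}^+(-\tau,-\xi)^*$, it is enough to estimate $G_k^+$. Its integral is the Fresnel integral $\int_0^\infty\exp(\ii pz-\ii p^2\xi/2)\,\dd p$, with $z=k|\xi|-\tau\,\mathrm{sgn}\,\xi$ and $\Im z\geq0$. It is continuous for $\xi\neq0$, holomorphic in $k$, and bounded by $1/\Im z$. Van der Corput's estimates \cite{Stein}, with the monotone amplitude $\mathrm{e}^{-p\Im z}$, also give
\begin{equation}\label{bounds}
|G_k^+|\leq C|\xi|^{-1/2},\qquad\text{and}\qquad |G_k^+|\leq C/|\Re z|\quad\text{if }\xi\,\Re z<0,
\end{equation}
with $C$ independent of $k$.

Fix $0<\delta<\alpha-3/2$, and let $X$ be the Banach space of continuous functions with finite norm $\|m\|=\sup r^{-\delta}|m|$. Let $G$ be any kernel that is continuous for $\xi\neq0$ and obeys the first bound in Eq.~\eqref{bounds}. Then $Km=G\star(vm)$ satisfies
\begin{equation}\label{volt}
|Km|\leq C'\|m\|\int_{\mathbb{R}}|\xi-s|^{-1/2}(1+|s|)^{-\beta}\dd s,\qquad\beta=\alpha-\delta-1>\tfrac12,
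\end{equation}
and the integral is bounded uniformly in $\xi$. Three contributions to the norm of $K$ tend to zero as $L\to\infty$, uniformly in $G$: source points with $r>L$, observation points with $r>L$, and pairs with $|\xi-s|<1/L$. Up to a small error, we may thus cut $G$ off to a compact subset of $\{\xi\neq0\}$. Hence $K$ is compact by the Arzel\`{a}--Ascoli theorem, and locally uniform convergence of such kernels on $\{\xi\neq0\}$ implies norm convergence of the operators. In particular, $K_k^\pm$ is compact, holomorphic in the open half-plane, and norm continuous up to the real axis.

To treat large $k$, suppose first that $G$ is supported in $\xi>0$ or in $\xi<0$. Divide the $s$ axis into finitely many intervals, each contributing at most $\frac12\|m\|$ to Eq.~\eqref{volt}. Estimating $m$ on these intervals in succession gives $\|m\|\leq C''\|(1-K)m\|$, with $C''$ independent of $G$. Now split $G_k^+$ into its parts with $\xi>0$ and $\xi<0$. As $|k|\to\infty$, the bounds in terms of $z$ show that the second part tends to zero locally uniformly if $\Re k\geq0$, and the first does so if $\Re k\leq0$. Therefore $(1-K_k^\pm)^{-1}$ exists and is uniformly bounded for large $|k|$. Also $K_k^+\to0$ as $k\to\ii\infty$.

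The analytic Fredholm theorem \cite{Steinberg} states that, for a holomorphic family of compact operators $K_k$ on a connected domain, $(1-K_k)^{-1}$ is meromorphic if it exists at one point. Hence $m^\pm(k)=(1-K_k^\pm)^{-1}1$ are meromorphic in the two half-planes.

It remains to join them. Let $k$ be real, and let $m\in X$ satisfy $m=c+K_k^\pm m$ with $c=0$ or $1$. Put $\psi=me_k$ and $w=\psi-ce_k$. The $L^2$ norm of $v\psi$ is integrable in $\xi$, and the equation reads
\[
w(\xi)=\ii\int_{-\infty}^\xi U_0(\xi-s)\,\Pi\, v\psi\,\dd s-\ii\int_\xi^\infty U_0(\xi-s)(1-\Pi)\,v\psi\,\dd s.
\]
Here $\Pi$ projects on the frequencies below $k$ for the upper sign, and above $k$ for the lower sign. Thus $w$ is a bounded continuous $L^2$ solution of $Hw=-cve_k$. Its limits $w_\pm=\lim_{\xi\to\pm\infty}U_0(-\xi)w(\xi)$ lie in the ranges of $\Pi$ and $1-\Pi$, so they are orthogonal.

On the other hand, $\frac{\dd}{\dd\xi}\int\zeta^*w\,\dd\tau=\ii c\int\zeta^*ve_k\,\dd\tau$ for every $L^2$ solution $\zeta$. By $S=1$ and Eq.~\eqref{orth}, this gives $w_+=w_-$. Both limits must vanish, and so
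\begin{equation}\label{Jost}
w(\xi)=\ii c\int_{-\infty}^\xi U(\xi,s)\,ve_k\,\dd s=-\ii c\int_\xi^\infty U(\xi,s)\,ve_k\,\dd s.
\end{equation}
The case $c=0$ shows that $1-K_k^\pm$ is injective, hence invertible, for all real $k$. The case $c=1$ shows that $m^+=m^-$ there. By Morera's theorem, $m^\pm$ form one meromorphic function without real poles. It is bounded near infinity, with limit $1$. Liouville's theorem now gives a finite sum
\begin{equation}\label{rational}
m(k)=1+\sum_{\lambda\notin\mathbb{R}}\ \sum_{p\geq1}\frac{m_{\lambda,p}(\tau,\xi)}{(k-\lambda)^p}.
\end{equation}

By Eq.~\eqref{Jost}, $w$ is continuous in every $\mathcal{H}^n$ and tends to zero there as $|\xi|\to\infty$. For real $k$, the function $m(k)-1$ is therefore smooth, has bounded derivatives, and vanishes as $r\to\infty$. The coefficients $m_{\lambda,p}$ are linear combinations of finitely many such functions and share these properties. The equation $H\psi_k=0$ extends from real $k$ to all $k$ off the poles. The operator $W=1+\sum m_{\lambda,p}(D-\lambda)^{-p}$ thus maps free solutions to solutions of $H\zeta=0$, and it tends to $1$ in norm as $|\xi|\to\infty$. Hence $W=W_\pm$, and in particular $W$ is unitary.

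\subsection{The recovery of the Gram formula}

Let $\tilde B(k)$ be the product of the factors $(k-\lambda)/(k-\lambda^*)$ over the poles $\lambda$ of $m$ in the upper half-plane, counted with their orders. The operator $\tilde T=W\tilde B(D)$ is unitary, and its symbol $\tilde Bm$ has poles only in the lower half-plane.

For $f_a=\partial_l^de_l|_{l=\kappa}$, the integral $\int_\tau^\infty f_a^*e_k\,\dd\tau'$ is $e_k$ times a rational function of $k$ that vanishes at infinity. Its only pole is $\kappa^*$, with principal part $\ii\,d!/(k-\kappa^*)^{d+1}$. Matching the principal parts of $\tilde B\psi_k$ gives
\begin{equation}\label{Ttilde}
\tilde Tg=g+u^\TT\int_\tau^\infty f^*g\,\dd\tau',
\end{equation}
where $f_a\in V$ and the $u_a$ are multiples of Laurent coefficients of $\tilde B\psi_k$. The $u_a$ solve $Hu_a=0$ and decay exponentially, with their derivatives, as $\tau\to-\infty$. By Eq.~\eqref{rational}, the kernel $u(\tau)^\TT f^*(\tau')$ decays exponentially in $\tau'-\tau>0$, uniformly in $\tau$. After regrouping, we may assume that the $f_a$ are linearly independent functions on $\mathbb{R}^2$, and likewise the $u_a$. Let $F$ be the span of the $f_a$, let $M$ be their Gram matrix, and put $Q=\int_{-\infty}^\tau u^*u^\TT\dd\tau'$.

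For $\tau<\tau'$, the kernels of $\tilde T^\dagger\tilde T-1=0$ and $\tilde T\tilde T^\dagger-1=0$ are
\begin{equation}\label{unit}
[u^\TT+f^\TT Q](\tau)\,f^*(\tau')=0,\qquad u(\tau)^\TT\,[f^*+Mu^*](\tau')=0.
\end{equation}
The first identity gives $u^\TT=-f^\TT Q$, and hence $u_\tau^\TT=(f^\TT u^*f^\TT-f_\tau^\TT)Q$. Both $Q_\tau=u^*u^\TT$ and $Q_\xi=\frac{\ii}{2}(u^*u_\tau^\TT-u_\tau^*u^\TT)$ are then smooth matrices times $Q$. A constant vector $z$ with $Qz=0$ at one point therefore has $Qz=0$ everywhere. This implies $u^\TT z\equiv0$ and $z=0$. So $Q$ is everywhere invertible, which means that the $u_a$ are independent on each half-line $\tau<\tau'$ at each $\xi$. The second identity now gives $u^\TT=-f^\TT M^{-1}$. Thus $\tilde T$ is the operator $T$ of Eq.~\eqref{T}, and $\varrho=\tilde Bm$.

We next prove condition (a). By Eqs.~\eqref{expand}, \eqref{grad}, and \eqref{rational}, the gradient of $\ln\det M$ tends to a constant as $r\to\infty$. For any vector $\mathbf{n}$ in the $(\tau,\xi)$ plane, it follows that
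\begin{equation}\label{lin}
\ln\det M(s\mathbf{n})+\ln\det M(-s\mathbf{n})=o(s),\qquad s\to+\infty.
\end{equation}
Choose $\mathbf{n}$ so that the numbers $\ell_\kappa=\ln|e_\kappa(\mathbf{n})|$ are distinct for the finitely many $\kappa$ occurring in $F$. This is possible because $\Im\kappa>0$ and $\Im(\kappa^2)$ determine $\kappa$. Let $Z$ act on each of these $V_\kappa$ as multiplication by $\ell_\kappa$, and on exterior products by the Leibniz rule. Let $\Lambda_+$ and $\Lambda_-$ be the largest and smallest eigenvalues of $Z$ that occur in $f_1\wedge\dots\wedge f_n$.

By elimination, choose the basis so that the components of the $f_a$ with largest $\ell_\kappa$, lying in $V_{\kappa_a}$ say, are independent. Then $\Lambda_+=\sum_a\ell_{\kappa_a}$. Along $s\mathbf{n}$, the matrix $M_{ab}/(e_{\kappa_a}^*e_{\kappa_b})$ differs by exponentially small terms from the similarly normalized Gram matrix of these components. The latter has polynomial entries and a positive determinant. Hence $\ln\det M(s\mathbf{n})=2\Lambda_+s+o(s)$. In the same way, $\ln\det M(-s\mathbf{n})=-2\Lambda_-s+o(s)$. Equation~\eqref{lin} forces $\Lambda_+=\Lambda_-$, so $f_1\wedge\dots\wedge f_n$ is an eigenvector of $Z$. Then $F$ is invariant under $Z$, which is (a). Comparing Eq.~\eqref{far} with $m\to1$ also gives $\tilde B=B$.

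For (b), suppose that $e_\kappa\in F$. Then $Te_\kappa=0$, so $\tilde Bm$ vanishes identically at $k=\kappa$. If $\kappa$ is a pole of $m$, this contradicts the choice of $\tilde B$. Otherwise it contradicts $\tilde B(\kappa)\neq0$ and $m(\kappa)\to1$.

\subsection{The emergence of the dispersion relation}

Fix $\xi$, and let $h$ be a smooth function of compact support with $\int e_{b_j}^*h\,\dd\tau=0$ for all $j$. Then $E(D)h$ also has compact support. Equation~\eqref{inter} gives $RT=TR_0$, so $RT[E(D)-\ii]h=Th$. The corresponding functions $y_j$ in Eq.~\eqref{Lax} are $-\int_\tau^\infty q_j^*Th\,\dd\tau'$, since $Th$ vanishes for large $\tau$. Therefore
\begin{equation}\label{key}
DTh+\ii\sum_j\sigma_jq_j\int_\tau^\infty q_j^*\,Th\,\dd\tau'
=T\Big(Dh+\ii\sum_j\sigma_ja_j^2e_{b_j}\int_\tau^\infty e_{b_j}^*h\,\dd\tau'\Big).
\end{equation}
At a given $\tau$, both sides depend only on the restriction of $h$ to $[\tau,\infty)$. The $N$ conditions on $h$ can be met by changing it to the left of $\tau$, so they can be dropped. All integral kernels in Eq.~\eqref{key} are bounded, so a cutoff extends the identity to $h\in V$. There its right side is $TE(D)h$.

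For $h\in F$, the left side vanishes. Thus $E(D)h$ lies in the kernel $F$ of $T$. This is condition (c), which by Sec.~\ref{sec2b} restricts the points $\kappa$ to the MI roots.

To recover the fields, take $h=e_k$ with $k=b_l+\ii\epsilon$, multiply Eq.~\eqref{key} by $\ii\epsilon$, and let $\epsilon\downarrow0$. The right side tends to $-\sigma_la_l^2Te_{b_l}$. As $\tau'\to+\infty$, we have $q_j^*Te_k=[a_jB(k)+o(1)]e_{b_j}^*e_k$, uniformly for small $\epsilon$. Since the $b_j$ are distinct, $\epsilon\int_\tau^\infty q_j^*Te_k\,\dd\tau'\to a_lB(b_l)\delta_{jl}$. The left side therefore tends to $-\sigma_la_lB(b_l)q_l$. We obtain $q_l=a_lTe_{b_l}/B(b_l)$, which is Eq.~\eqref{RW}.

Finally, the solution determines $F$. Suppose that it arises from some admissible $F$. For real $k$, Eq.~\eqref{far} shows that $w=Te_k/B(k)-e_k$ is an $L^2$ solution of $Hw=-ve_k$ whose norm vanishes as $\xi\to-\infty$. It is thus given by Eq.~\eqref{Jost}, and $\varrho=Bm$. The function $\varrho$ is holomorphic in the upper half-plane, and by (b) it vanishes identically at no $k$ there. Hence $B=\tilde B$, $T=\tilde T$, and $F$ is the kernel of $\tilde T$ on $V$, which depends only on $v$. The theorem is proved.

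\section{The possible rogue waves in defocusing nonlinear fibers}\label{sec4}

Two orthogonally polarized waves in a randomly birefringent fiber with normal dispersion obey Eq.~\eqref{model} with $N=2$ and $\sigma_1=\sigma_2=-1$ \cite{Frisquet}. Two of the four zeros of $E'$ are then real and lie outside the interval between $b_1$ and $b_2$. Inside it, $E'$ is strictly concave, with maximum $1-(a_1^{2/3}+a_2^{2/3})^3/(b_1-b_2)^2$. Therefore RWs exist if and only if
\begin{equation}\label{region}
|b_1-b_2|^{2/3}<a_1^{2/3}+a_2^{2/3}.
\end{equation}
This is the region found for the solution \eqref{fund} in Refs.~\cite{Baronio14,QLZ}. The theorem shows that no RW of any form exists outside it, whatever the instability at finite modulation frequency. Inside it there is one simple MI root. The RWs then form one family for each order $n\geq1$, with $2n$ real parameters and $\deg\Delta=n(n+1)$.

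The boundary of this region shows how the baseband criterion has to be read. There $E'$ has a real double zero $k_0$, with $E'''(k_0)<0$. Substituting $-\Omega=k_0+\mu z$ into Eq.~\eqref{MI} gives $z^2/2+1/24+O(\mu)=0$. The gain is $\mu^2/\sqrt{12}+O(|\mu|^3)$, so the unstable band reaches zero frequency, and yet there is no RW. The exact condition is that the gain have a nonzero slope at zero frequency.

More modes allow other families. For $N=3$, take $(b_1,b_2,b_3)=(-1,0,1)$, $a_1^2=a_3^2=125/32$, and $a_2^2=11/16$. Then
\[
E'(k)=\frac{(k^2+1/4)^2(k^2-11)}{k^2(k^2-1)^2},
\]
so this defocusing background has the double MI root $\kappa=\ii/2$. Its families are labeled by two integers $(n_1,n_2)$. The choices $(0,1)$ and $(1,1)$ give $\deg\Delta=4$, which cannot occur with two defocusing components.

For any $N$, Eq.~\eqref{far} gives the intensity tail of every RW. Its leading term depends only on the participating MI roots and the integers $\gamma_\kappa$, and determines them. These data can therefore be read from the tail without knowledge of the coefficients $c_{s,d}$.

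\section{Conclusion}\label{sec5}

We have classified all solutions of the $N$-component NLSE that are localized in the sense of Eq.~\eqref{loc}. Such a solution is transparent to linear waves, and this forces it to be a rational modulation built on the complex roots of the zero-frequency MI dispersion relation. The correspondence between MI and RWs thus holds for all RWs, and it yields their existence criterion, their families, and their parameter counts. We have also obtained the selection rule of fundamental patterns for any number of components.

The theorem assumes nonzero amplitudes and distinct frequencies. It does not concern breathers, RWs superposed on solitons, or transient peaks in a field that never returns to the background. We do not know whether the exponent $3/2$ can be lowered.

\end{document}
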